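\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\A{\mathscr A}\def\AA{\mathbb A}\def\BB{\mathbb B}
\def\H{\mathcal H}\def\NN{\mathcal N}\def\F{\mathcal F}\def\D{\mathcal D}
\def\sm{\mathsf m}\def\se{\mathsf e}\def\si{\mathsf i}\def\sfb{\mathsf b}\def\sX{\mathsf X}
\def\eps{\varepsilon}\def\dd{\,\mathrm d}\def\res{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\Gr}{Gr}

\title{The sharp dimension and rectifiability of $\mathscr A$-free measures}
\author{Claude}
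\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathscr A$ be a linear constant-coefficient operator of any order on $\R^d$. We prove that, on a set of zero $\ell$-dimensional Hausdorff measure, the polar of an $\mathscr A$-free measure is annihilated by the principal symbol along a whole subspace of dimension $d-\ell+1$. This is optimal for every $\ell$, and the case $\ell=d$ is the structure theorem of De Philippis and Rindler. We also prove the corresponding rectifiability theorem. As a consequence we obtain the dimension conjecture of Arroyo-Rabasa, De Philippis, Hirsch and Rindler, including its endpoint.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be open and let $\mu\in\mathcal M(\Omega;\R^m)$ be a finite Radon measure such that
\[
\A\mu:=\sum_{|\alpha|\le k}A_\alpha\partial^\alpha\mu=0\qquad\text{in the sense of distributions,}
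\]
where $k\ge1$ and the $A_\alpha$ are constant real matrices. Write $\AA^k(\xi):=\sum_{|\alpha|=k}A_\alpha\xi^\alpha$. De Philippis and Rindler \cite{DR} proved that, on Lebesgue null sets, the polar $\frac{\mathrm d\mu}{\mathrm d|\mu|}$ belongs to the wave cone $\Lambda_\A:=\bigcup_{\xi\ne0}\ker\AA^k(\xi)$. We determine what can be said on sets of lower dimension.

Flat measures suggest the answer. If $V$ is a $j$-plane, then $\lambda\,\H^j\res V$ is annihilated by the principal part of $\A$ exactly when $\AA^k(\xi)\lambda=0$ for all $\xi\in V^\perp$. This leads to the closed cones
\[
\NN^j_\A:=\bigcup_{V\in\Gr(j,d)}\ \bigcap_{\xi\in V^\perp}\ker\AA^k(\xi),\qquad \NN^0_\A\subset\dots\subset\NN^{d-1}_\A=\Lambda_\A,
\]
introduced by Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}. These authors proved that on $\H^\ell$-null sets the polar lies in
\[
\Lambda^\ell_\A:=\bigcap_{V\in\Gr(\ell,d)}\ \bigcup_{\xi\in V\setminus\{0\}}\ker\AA^k(\xi)\ \supset\ \NN^{\ell-1}_\A .
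\]
The two cones agree for first-order operators, but in higher order they can be far apart. We show that the smaller one is the right one. Put $\theta^{*\ell}(x):=\limsup_{r\to0}r^{-\ell}|\mu|(B(x,r))$.

\begin{theorem}\label{main}
Let $\mu\in\mathcal M(\Omega;\R^m)$ be $\A$-free, let $\ell\in\{1,\dots,d\}$, and let $\Omega_\ell$ be the set of points where $\frac{\mathrm d\mu}{\mathrm d|\mu|}\notin\NN^{\ell-1}_\A$.
\begin{itemize}
\item[(i)] $\theta^{*\ell}<\infty$ holds $|\mu|$-a.e.\ in $\Omega_\ell$. In particular, if $\H^\ell(E)=0$, then
\[
\frac{\mathrm d\mu}{\mathrm d|\mu|}(x)\in\NN^{\ell-1}_\A\qquad\text{for $|\mu|$-a.e.\ $x\in E$.}
\]
\item[(ii)] The restriction of $|\mu|$ to $\Omega_\ell\cap\{\theta^{*\ell}>0\}$ is $\ell$-rectifiable, that is, absolutely continuous with respect to $\H^\ell$ on a countably $\ell$-rectifiable set.
\end{itemize}
\end{theorem}

\begin{remark}\label{sharp}
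The cone in (i) cannot be reduced. If $\A$ is homogeneous, every unit vector of $\NN_\A^{\ell-1}$ is the polar of a flat $\A$-free measure on an $(\ell-1)$-plane. No rank condition on $\A$ is assumed.
\end{remark}

\begin{remark}
The theorem also holds if $\A\mu$ is a measure. As in \cite{DR}, one treats $\A\mu$ as an additional unknown entering at order zero.
\end{remark}

\begin{remark}
The theorem of \cite{ADHR}, with the larger cone $\Lambda_\A^\ell$, applies to all null sets of the integral-geometric measure. We make no claim about those sets.
\end{remark}

\subsection{The dimension conjecture}

Theorem \ref{main} gives a positive answer to \cite[Conjecture 1.6]{ADHR}, in the endpoint form stated after it. According to \cite{ADHR}, the question was also raised by Rai\c t\u a; see \cite{AW} for a related conjecture.

\begin{corollary}\label{conj}
If $\NN^{\ell-1}_\A=\{0\}$, then every $\A$-free measure satisfies $|\mu|\ll\H^\ell$, and $|\mu|\res\{\theta^{*\ell}>0\}$ is $\ell$-rectifiable. If $\A$ is homogeneous and $\Lambda_\A\neq\{0\}$, the least Hausdorff dimension of a set charged by an $\A$-free measure is $\min\{j:\NN^j_\A\ne\{0\}\}$.
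\end{corollary}

The conjecture was known for first-order systems and for scalar operators of second order \cite{ADHR}; see also \cite{AR20}. Stolyarov \cite{S} extended the dimension bounds given by the cones $\Lambda^\ell_\A$ to Fourier constraints. Ayoush \cite{Ay} showed that these bounds are not sharp: he found an operator on $\R^3$ for which the bound $1$ improves to $3/2$. A martingale model of the problem was solved in \cite{ASW}. The following examples show how large the gap was.

\begin{corollary}\label{odd}
Let $d\ge3$, let $k\ge2d-3$ be odd, and let $\A$ be a generic homogeneous scalar operator of order $k$. Then $\Lambda^2_\A=\R$, so that \cite{ADHR} gives only $|\mu|\ll\H^1$. Nevertheless, every $\A$-free measure satisfies $|\mu|\ll\H^{d-1}$.
\end{corollary}

\subsection{Generalized derivatives}

\begin{corollary}\label{pot}
Let $\mathscr B$ be a homogeneous constant-coefficient operator whose symbol $\BB(\xi)$ is injective for $\xi\ne0$. Suppose that
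\[
\bigcap_{\xi\in W\setminus\{0\}}\operatorname{im}\BB(\xi)=\{0\}\qquad\text{for all }W\in\Gr(d-\ell+1,d).
\]
If $\mathscr Bu$ is a finite measure, then $|\mathscr Bu|\ll\H^\ell$, and its part of positive upper $\ell$-density is $\ell$-rectifiable.
\end{corollary}

For $\ell=1$ the hypothesis is Van Schaftingen's cancellation condition \cite{VS}. For complex-elliptic operators, the bound $|\mathscr Bu|\ll\H^{d-1}$ was recently obtained by Arroyo-Rabasa \cite{AR26}.

\subsection{Sketch of the proof}

Near a point with polar $\lambda\notin\NN_\A^{\ell-1}$, the positive measure $\nu=|\mu|$ almost solves the scalar equation $p(\partial)\nu=0$, where $p(\xi)=|\AA^k(\xi)\lambda|^2$. This equation need not become elliptic after projection onto any $\ell$-plane, so the method of \cite{ADHR} is not available. We follow instead the average $\int r^{-\ell}\nu(B(y,r))\dd\nu(y)$ as $r\to0$. By a monotonicity formula, it increases at most by the square of the failure of $\nu$ to be invariant along an $\ell$-plane. It decreases by the square of the spread of $\nu$ normal to that plane. The main task is to show that the gain at one scale is a small fraction of the loss at larger scales.

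For this we regard $\nu$ as a superposition of waves with velocities $\nabla p(\xi)$, and we use a dichotomy modelled on the broad--narrow analysis of Bourgain and Guth \cite{BG}. If $\ell+1$ independent velocities are present, the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT} yields a power gain. Moreover, one of the waves must leave the plane, and by positivity it can only do so where $\nu$ has mass. Otherwise all velocities lie in an $\ell$-plane $V$. Then $\nu$ satisfies additional equations, given by the derivatives $\partial_ep$ with $e\in V^\perp$, and we repeat the dichotomy at a smaller scale. After boundedly many steps the accumulated equations force invariance.

Very flat regions are treated by linearization, as in Allard's regularity theory \cite{All}. The errors due to the variation of the polar are square summable, and a stopping time in the style of David and Semmes \cite{DS} concludes the proof.

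\section{Proof of the main theorem}

For $\ell=d$, Theorem \ref{main} is \cite[Theorem 1.1]{DR}. We therefore fix $1\le\ell\le d-1$.

\subsection{Notation}

Fix a compact set $\mathcal K\subset\R^m\setminus\NN^{\ell-1}_\A$ and put
\[
p_\lambda(\xi):=|\AA^k(\xi)\lambda|^2,\qquad \mathcal P:=\{p_\lambda:\lambda\in\mathcal K\}.
\]
No $p\in\mathcal P$ vanishes on a subspace of dimension $d-\ell+1$. By homogeneity, for $V\in\Gr(\ell,d)$,
\begin{equation}\label{nondeg}
p=0\ \text{ on }\ \xi+V^\perp\quad\Longrightarrow\quad\xi\in V^\perp .
\end{equation}
Constants may depend on $d,\ell,\A,\mathcal K$. A \emph{polynomial} is real, homogeneous and of degree at most $2k$. We write $\bar q:=q^{d+2}$ and $n_0:=2k(d+2)+1$.

Suppose that $\nu\ge0$ and $\nu(B(0,s))\le Cs^{\ell+1/2}$ for $s\ge1$. Then $(1+|y|^2)^{-\lceil d/2\rceil}\nu$ is finite, so $\hat\nu$ has order at most $d+1$. A distribution of order $n$ annihilates test functions that vanish to order $n$ on its support \cite[Theorem 2.3.3]{H}. Hence
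\begin{equation}\label{spec}
\bar q(\partial)\nu=0\quad\Longleftrightarrow\quad q=0\text{ on }\supp\hat\nu .
\end{equation}

Cubes are dyadic. A cube $Q$ has side $l_Q$, centre $x_Q$ and $j$-th ancestor $Q^{(j)}$, and $\D_N(Q)$ is the family of its descendants $N$ generations below. For a family $\F$, we denote by $\F^{(j)}$ the set of $j$-th ancestors, without repetition. Let $L:=1000d$, $r_Q:=Ll_Q$, and let $B_Q$ be the open ball $B(x_Q,r_Q)$. Thus $5Q\subset\frac1{100}B_Q$. Fix $N_*$ such that $30B_Q\subset3Q^{(N_*)}$. For a ball $B$ of radius $r$, let $\mathcal T^n(B)$ be the set of $\varphi\in C_c^\infty(B)$ with $r^i\|D^i\varphi\|_\infty\le1$ for $0\le i\le n$.

Given a finite positive measure $\nu$ on $\R^d$, define
\begin{align*}
\sm(Q)&:=l_Q^{-\ell/2}\,\nu(B_Q),\\
[q]_Q&:=l_Q^{-\ell/2}\sup_{\varphi\in\mathcal T^{n_0}(B_Q)}\Big|\int\bar q(r_Q\partial)\varphi\dd\nu\Big|,\qquad \se(Q):=\min_{p\in\mathcal P}\,[p]_Q,\\
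\si(Q)&:=l_Q^{-\ell/2}\min_{V\in\Gr(\ell,d)}\ \sup_{v\in V,\,|v|\le1}\ \sup_{\varphi\in\mathcal T^{7n_0}(30B_Q)}\Big|\int r_Q\,\partial_v\varphi\dd\nu\Big|.
\end{align*}
These measure the mass, the error in the equation, and the lack of invariance. Fix a minimizer $V_Q$ in the last formula. Let $\Pi_Q$ be the orthogonal projection onto $V_Q$, and let $A_Q$ be the translate of $V_Q$ through the barycentre of $\nu\res2B_Q$. Put
\begin{align*}
\sfb(Q)^2&:=l_Q^{-\ell-2}\iint_{2B_Q\times2B_Q}|\Pi_Q^\perp(y-y')|^2\dd\nu\dd\nu
=\frac{2\nu(2B_Q)}{l_Q^{\ell+2}}\int_{2B_Q}\dist(y,A_Q)^2\dd\nu,\\
\sX(Q)&:=\si(Q)^2+\sfb(Q)^2\le Cl_Q^{-\ell}\nu(30B_Q)^2 .
\end{align*}
If $B_Q\subset B_R$ and $l_Q\ge2^{-N}l_R$, then $[q]_Q\le C_N[q]_R$. For $Q\in\D_N(R)$ we also have $\si(Q)\le C_N\si(R)$. By bounded overlap,
\begin{equation}\label{trivial}
\sum_{Q\in\D_N(R)}\si(Q)^2\le C2^{\ell N}l_R^{-\ell}\nu(3R)^2\qquad\text{for }N\ge N_*.
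\end{equation}

Let $a_*$ be the infimum of all $a\ge0$ for which there are constants $C$ and $C_N$ such that
\begin{equation}\label{growth}
\sum_{Q\in\D_N(R)}\sm(Q)^2\le C2^{aN}\sm(R)^2+C_N\se(R)^2\qquad\text{for all }\nu,\ R,\ N.
\end{equation}
Clearly $a_*\le\ell$. Put $\sigma:=\frac1{8(\ell+2)}$. The key estimate is the following.

\begin{proposition}\label{key}
\emph{(a)} For every $\eps>0$ there are $N_\eps$ and $C_\eps$ such that, for every $\nu$ and every family $\F$ of cubes of equal size,
\[
\sum_{\F}\si^2\le\eps\sum_{j\ge0}2^{(a_*-\sigma)j}\sum_{\F^{(j)}}\sX+C_\eps\sum_{j=0}^{N_\eps}\sum_{\F^{(j)}}\se^2 .
\]
\emph{(b)} $a_*=0$.
\end{proposition}

\subsection{Irregular cubes and very flat cubes}

We call $Q$ \emph{$K$-regular} if $\nu(B_{Q^{(j)}})\le K2^{(\ell+1/2)j}\nu(B_Q)$ for all $j\ge0$.

\begin{lemma}\label{irregular}
There is $K_*$ such that, if $K\ge K_*$ and $\F$ is a family of cubes of equal size, none of them $K$-regular, then
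\[
\sum_{Q\in\F}l_Q^{-\ell}\nu(3Q)^2\le\frac CK\sum_{j\ge0}2^{-j/2}\sum_{\F^{(j)}}\sX .
\]
\end{lemma}

\begin{proof}
Let $\vartheta(Q):=l_Q^{-\ell}\nu(B_Q)$. We claim that there is $c_0>0$, and for each $h$ some $\tau_h>0$, with the following property. Suppose that $R$ is $1$-regular and $\sX(R)<\tau_h\sm(R)^2$. If $Q'\subset R$, $l_{Q'}\ge2^{-h}l_R$ and $\dist(x_{Q'},A_R)\le r_{Q'}/2$, then $\vartheta(Q')\ge c_0\vartheta(R)$.

Indeed, normalize $l_R=\nu(B_R)=1$, so that $\nu(30B_R)\le C$. Along a sequence with $\sX(R)\to0$, any weak* limit is invariant along a plane $V$, and in $2B_R$ it is carried by a translate $A$ of $V$. It therefore equals $t\H^\ell\res A$ in $2B_R$. Since $\overline{B_R}$ has mass at least $1$, we have $t\ge c$. Lower semicontinuity on the open balls $B_{Q'}$ gives the claim.

Fix $h$ with $2^{-h/2}<c_0$ and put $K_*:=2^{h/2}$. For $Q\in\F$, let $j$ maximize $2^{-j/2}\vartheta(Q^{(j)})$ and put $R:=Q^{(j)}$. Then $R$ is $1$-regular and
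\begin{equation}\label{low}
l_Q^{-\ell}\nu(3Q)\le\vartheta(Q)<K^{-1}2^{-j/2}\vartheta(R).
\end{equation}
The cube $Q':=Q^{((j-h)_+)}$ satisfies $\vartheta(Q')\le2^{-h/2}\vartheta(R)$, by maximality if $j\ge h$ and by \eqref{low} otherwise. So if $\sX(R)<\tau_h\sm(R)^2$, the set $3Q\subset3Q'$ is at distance at least $2^{-h}l_R$ from $A_R$. By Chebyshev's inequality, the sum of $\nu(3Q)$ over all $Q$ associated with $R$ is then at most $C\sX(R)/\vartheta(R)$. If $\sX(R)\ge\tau_h\sm(R)^2$, the same bound holds because the sum is at most $C\nu(B_R)$. Multiply by \eqref{low} and sum over $R$.
\end{proof}

\begin{lemma}\label{flat}
There is $A_0$ such that, if $N\ge N_*$ and $\sX(R)\le2^{-A_0N}\sm(R)^2$, then
\[
\sum_{Q\in\D_N(R)}\si(Q)^2\le C4^{-N}\sX(R)+C_N\se(R)^2 .
\]
\end{lemma}

\begin{proof}
Normalize $r_R=\nu(2B_R)=1$. Write $\sX,\se$ for $\sX(R),\se(R)$, and put $r:=2^{-N}$, $s:=\sX^{1/2}+\se$, $t:=\sX+\se$. Then $\sX\le Cr^{A_0}$, and by \eqref{trivial} we may assume that $\se\le r^{A_0/2}$. So $s$ is small when $A_0$ is large. If $A_R$ misses $\frac14B_R$, then $\nu(3R)\le C\sX$ and \eqref{trivial} suffices.

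Otherwise, use coordinates $(x,z)\in V_R\times V_R^\perp$ in which $A_R=\{z=0\}$ and $x_R$ lies on $\{x=0\}$. Let $\zeta(z)$ be a cut-off supported in $|z|<\frac14$ and equal to $1$ for $|z|\le\frac18$. On $U:=\{x\in V_R:|x|<\frac12\}$ define the measures
\[
\langle g,f\rangle:=\int f(x)\zeta(z)\dd\nu,\qquad\langle h,f\rangle:=\int f(x)\,z\,\zeta(z)\dd\nu,
\]
and let $T:=g\otimes\delta_0-\sum_ih_i\otimes\partial_i\delta_0$. We write $O_n(t)$ for a distribution bounded by $Ct\|\varphi\|_{C^n}$ on test functions $\varphi$. By Taylor's formula, $\nu-T=O_2(\sX)$ in $B_R\cap\{x\in U\}$. If $p$ attains $\se$, we get $\bar p(\partial)T=O_{n_0+1}(t)$.

We have $z_iT=h_i\otimes\delta_0$ and
\[
\bar p(\partial)(z_iT)=z_i\,\bar p(\partial)T+(\partial_i\bar p)(\partial)T ,
\]
where $\partial_i\bar p$ is the derivative in the variable dual to $z_i$. Applying $\bar p(\partial)$ once more shows that $\bar p^2(\partial)$ maps each $h_i\otimes\delta_0$, and hence also $g\otimes\delta_0$, to $O_{2n_0+1}(t)$. Expand $\bar p^2=\sum_\gamma p_\gamma(\xi')(\xi'')^\gamma$ with $(\xi',\xi'')\in V_R\times V_R^\perp$. Testing with $f(x)z^\gamma\zeta(z)$ shows that $p_\gamma(\partial)g$ and $p_\gamma(\partial)h$ are $O_{2n_0+1}(t)$.

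By \eqref{nondeg}, the homogeneous symbol $\mathcal L(\xi'):=\sum_\gamma p_\gamma(\xi')^2|\xi'|^{2|\gamma|}$ is elliptic on $V_R$, uniformly in $p$ and $V_R$ by compactness. Both $\mathcal L(\partial)g$ and $\mathcal L(\partial)h$ are $O_{6n_0}(t)$. Cutting them off and convolving with a fundamental solution, we obtain on $\frac12U$
\[
g=g_0+O_{6n_0}(t),\qquad h=h_0+O_{6n_0}(t),\qquad\mathcal L(\partial)g_0=0,\quad\mathcal L(\partial)h_0=0 .
\]
Since $\nabla g=O_{7n_0}(s)$ and $|h|(U)\le Cs$, interior estimates give
\[
\|\nabla g_0\|_{C^1(\frac14U)}+\|h_0\|_{C^2(\frac14U)}\le Cs .
\]
Moreover, $g_0\ge c$ on $\frac14U$. Indeed, fix a bump $f\ge0$ supported in $\frac14U$. All but $C\sX$ of the mass of $2B_R$ lies in $\{|z|<\frac18\}$, so some bounded translate of $f(x)\zeta(z)$ along $V_R$ has $\nu$-integral at least $c$. Translating it back changes the integral by at most $Cs$, whence $\langle g,f\rangle\ge c/2$.

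Let $Q\in\D_N(R)$ have centre $(x_0,z_0)$ and put $J:=Dh_0(x_0)/g_0(x_0)$, so that $|J|\le Cs$. For $v\in V_R$ with $|v|\le1$ and $\varphi\in\mathcal T^{7n_0}(30B_Q)$,
\[
\int r\,\partial_{v+Jv}\varphi\dd\nu=r\int_{\{z=0\}}\Big[-\varphi\,\partial_vg_0+(g_0Jv-\partial_vh_0)\cdot\nabla_z\varphi+D_z^2\varphi(h_0,Jv)\Big]\dd x+O(r^{-C}t).
\]
The integral on the right vanishes for all but $Cr^{-\ell}$ cubes. On the support of $\varphi$ we have $|g_0Jv-\partial_vh_0|\le Crs$, so this term is at most $C(r^{\ell+1}s+r^{\ell-1}s^2)$. Using the graph of $J$ as a competitor in $\si(Q)$, we find
\[
\sum_Q\si(Q)^2\le Cr^2s^2+Cr^{-C}(s^4+t^2)\le Cr^2\sX+Cr^{-C}(\sX^2+\se^2).
\]
The exponent $C$ does not depend on $A_0$, and the lemma follows for large $A_0$.
\end{proof}

\subsection{Narrow cubes and broad cubes}

A \emph{frame} is an orthonormal $(d-\ell)$-tuple in $\R^d$. For a finite list $I$ of polynomials and a frame $F$, put
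\[
[I]_Q:=\max_{q\in I}\,[q]_Q,\qquad I_F:=I\cup\{\partial_eq:q\in I,\ e\in F\}.
\]
Let $\mathcal I_n$ be the compact family of lists obtained from some $\{p\}$, $p\in\mathcal P$, by $n$ successive operations $I\mapsto I_F$.

\begin{lemma}\label{narrow}
Given $K,\delta>0$, there are $S,n\ge1$ and $\eta>0$ with the following property. If $Q$ is $K$-regular, $I\in\mathcal I_n$ and $[I]_{Q^{(S)}}\le\eta\,\sm(Q^{(S)})$, then $\si(Q)\le\delta\,\sm(Q)$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples $\nu_j$ with $S=n=j$, $\eta=2^{-j^2}$, $Q=[0,1)^d$ and $\nu_j(B_Q)=1$. Among the $j$ frames that define $I$, there are $2k$ whose mutual distances tend to zero as $j\to\infty$. Along a subsequence, these converge to one frame $F$, the initial polynomials converge to some $p\in\mathcal P$, and $\nu_j$ converges weakly* to a measure $\nu$ with $\nu(B(0,s))\le CKs^{\ell+1/2}$ for $s\ge1$. In the limit, $\bar q(\partial)\nu=0$ on $\R^d$ for all $q=\partial_{e_1}\cdots\partial_{e_i}p$ with $0\le i\le2k$ and $e_1,\dots,e_i\in F$.

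Let $V:=F^\perp$. By \eqref{spec} and Taylor's formula, $p$ vanishes on $\xi+V^\perp$ for every $\xi\in\supp\hat\nu$. So $\supp\hat\nu\subset V^\perp$ by \eqref{nondeg}. By \eqref{spec} again, for $\varphi\in C_c^\infty$ the function $\varphi*\nu$ is polynomial on each translate of $V$. The integral of its modulus over an $\ell$-dimensional ball of radius $s$ is $O(s^{\ell+1/2})$, so it is constant there. Thus $\nu$ is invariant along $V$, and $\si(Q)\to0$ along the subsequence. This is a contradiction.
\end{proof}

We shall use the multilinear restriction theorem in the following form; see \cite[Section~5]{BCT} and \cite[Theorem 1.2]{Be}. Let $\Sigma_0,\dots,\Sigma_\ell$ be bounded smooth hypersurface patches in $\R^d$ whose unit normals always span a parallelepiped of volume at least $c$. Then, for $\gamma>0$ and every ball $B_\rho$ of radius $\rho\ge1$,
\[
\int_{B_\rho}\prod_{i=0}^\ell\big|\widehat{f_i\,\mathrm d\Sigma_i}\big|^{2/\ell}\le C\rho^\gamma\prod_{i=0}^\ell\|f_i\|_{L^2(\Sigma_i)}^{2/\ell}.
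\]
The constant depends only on $d$, $\gamma$, $c$ and bounds for the parametrizations. If $\hat u_i$ is supported within $O(1/\rho)$ of $\Sigma_i$, it follows that
\begin{equation}\label{bct}
\int_{B_\rho}\prod_{i=0}^\ell|u_i|^{2/\ell}\le C\rho^{\gamma}\prod_{i=0}^\ell\big(\rho^{-1}\|u_i\|_2^2\big)^{1/\ell}.
\end{equation}
To see this, centre $B_\rho$ at $0$, foliate the neighbourhood by translates $\Sigma_i+\tau e$ with $|\tau|\le C/\rho$, and expand $\exp(2\pi\mathrm i\tau\,e\cdot y)$ in its Taylor series.

We call $Q$ \emph{$(I,\delta)$-broad} if $\max_{q\in I,\,e\in F}[\partial_eq]_Q>\delta\,\sm(Q)$ for every frame $F$.

\begin{lemma}\label{broad}
Given $K,\delta,n$ and $A$, there are $C'$ and numbers $\eta_N>0$ with the following property. If $I\in\mathcal I_n$ and $[I]_R\le\eta_N\sm(R)$, then the $K$-regular $(I,\delta)$-broad cubes $Q\in\D_N(R)$ satisfy
\[
\sum_Q\sm(Q)^2\le C'2^{(a_*-2\sigma)N}\sfb(R)^2+C'2^{-AN}\sm(R)^2 .
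\]
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Normalize $l_Q=1$, $l_R=t:=2^N$ and $\sm(R)=1$, so that $\nu(B_R)=t^{\ell/2}$. Let $\nu':=\chi\nu$, where $\chi$ is a smooth cut-off at scale $t$ with $1_{3R}\le\chi\le1_{5R}$. Fix a small $\gamma>0$ and put $\rho:=t^{1-\gamma}$. Constants may now depend on $K,\delta,n,A,\gamma$. A quantity is \emph{negligible} if it is bounded by $Ct^{-A'}$, for any prescribed $A'$, once $\eta_N$ is small enough.

\emph{Step 1: Finding transversal waves.} Consider the pairs $(\tilde\nu,I)$, with $\tilde\nu\geq0$ and $I\in\mathcal I_n$, that satisfy two conditions. First, $\tilde\nu(B(0,s))\le CKs^{\ell+1/2}$ for $s\ge1$. Second, $\max_{q\in I,\,e\in F}[\partial_eq]\ge\delta$ for every frame $F$, where the brackets are computed for $\tilde\nu$ on the unit cube centred at $0$. These pairs form a compact set. For each cube $Q$ in the statement, a translate of $\nu'/\nu(B_Q)$ gives such a pair.

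For any such pair, the vectors $\nabla q(\xi)$, with $q\in I$ and $\xi$ in the Fourier support of $\tilde\nu$, span at least $\ell+1$ dimensions. Otherwise some frame would be orthogonal to all of them, contrary to \eqref{spec}. Hence there are $q_0,\dots,q_\ell\in I$, small balls $U_i$ and functions $\psi_i\in C_c^\infty(U_i)$ such that, for some $c>0$:
\begin{itemize}
\item[(1)] $|\nabla q_0(\xi_0)\wedge\dots\wedge\nabla q_\ell(\xi_\ell)|>c$ for all $\xi_i\in2U_i$;
\item[(2)] for each $V\in\Gr(\ell,d)$ there are $i$ and a unit $e\in V^\perp$ with $|\partial_eq_i|>c$ on $U_i$;
\item[(3)] $|\psi_i(D)\tilde\nu|>c$ on $B(0,c)$ for every $i$.
\end{itemize}
Here $\psi(D)$ is the Fourier multiplier with symbol $\psi$. With $c/2$ in place of $c$, these properties persist for nearby pairs. By compactness, finitely many choices of $(U_i,\psi_i)$ and a single $c$ suffice. It is therefore enough to bound $\int_RW^2$, where
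\[
W:=\min_i|w_i|,\qquad w_i:=\psi_i(D)\nu',
\]
for one choice satisfying (1) and (2).

\emph{Step 2: Energy bounds.} Let $\mathcal C$ be a family of cubes of equal side $l\in[1,t/4]$ that meet $5R$. Their balls lie in $B_R$, and $I$ contains an element of $\mathcal P$. So \eqref{growth} applies to each of them, with negligible error. The kernel of $\psi_i(D)$ is a Schwartz function, and hence
\begin{equation}\label{energy}
\Big\|\psi_i(D)\Big(\nu'\res\bigcup\mathcal C\Big)\Big\|_2^2\le Ct^{a_*+\gamma}\,l^{-\ell}\Big(\sum_{R'\in\mathcal C}\nu(B_{R'})\Big)^2+\text{negligible}.
\end{equation}
Taking $l=t/4$ gives $\|w_i\|_2^2\le Ct^{a_*+\gamma}$. Also $\|w_i\|_1\le Ct^{\ell/2}$.

\emph{Step 3: Frequency localization.} Let $\xi\in U_i$ and $|q_i(\xi)|\ge1/\rho$. Then
\[
\bar q_i(\partial)\big(\mathrm e^{-2\pi\mathrm i\xi\cdot y}f\big)=\bar q_i(-2\pi\mathrm i\xi)\,\mathrm e^{-2\pi\mathrm i\xi\cdot y}(1+T)f,
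\]
where $T$ is a differential operator with no term of order zero, whose coefficients of order $j$ are $O(\rho^j)$. Take $f:=\sum_{j<j_0}(-T)^j\chi$. Then $\chi=(1+T)f+O(t^{-\gamma j_0})$, so $\widehat{\nu'}(\xi)$ is negligible. Let $w_i^\sharp$ be obtained by restricting $\hat w_i$ to $\{|q_i|\le1/\rho\}$. We conclude that $w_i-w_i^\sharp$ is negligible in $L^2$ and in $L^\infty$.

\emph{Step 4: The multilinear bound.} Cover $R$ by $Ct^{\gamma d}$ balls of radius $\rho$. By (1), we can apply \eqref{bct} to the functions $w_i^\sharp$, with $\Sigma_i=\{q_i=0\}\cap2U_i$. This gives
\[
\int_RW^{2(\ell+1)/\ell}\le Ct^{(a_*-1)(\ell+1)/\ell+C\gamma}.
\]
By H\"older's inequality,
\begin{equation}\label{first}
\int_RW^2\le\Big(\int_RW\Big)^{\frac2{\ell+2}}\Big(\int_RW^{2(\ell+1)/\ell}\Big)^{\frac\ell{\ell+2}}\le Ct^{a_*-\frac1{\ell+2}+C\gamma}.
\end{equation}

\emph{Step 5: One wave leaves the plane.} Take $i$ and $e$ from (2) with $V=V_R$, and let $z(y):=(y-y_0)\cdot e$ with $y_0\in A_R$. On each line parallel to $e$, the Fourier transform of $w_i^\sharp$ is supported in an interval of length $C/\rho$. By Plancherel and Cauchy--Schwarz,
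\[
\int_{\{z=s\}}|w_i^\sharp|^2\le C\rho^{-1}\|w_i^\sharp\|_2^2\qquad\text{for every }s.
\]
So for a small $c_1$, at least half of $\|w_i^\sharp\|_2^2$ comes from $\{|z|\ge4c_1\rho\}$. In that region, the part of $\nu'$ in $\{|z|<3c_1\rho\}$ contributes negligibly to $w_i$.

Cover $5R\cap\{|z|\ge3c_1\rho\}$ by cubes $R'$ meeting it, with $c_1\rho/2<r_{R'}\le c_1\rho$. Their balls lie in $\{|z|\ge c_1\rho\}$, so Chebyshev's inequality gives $\sum\nu(B_{R'})\le Ct^{\ell/2+2\gamma}\sfb(R)^2$. By \eqref{energy},
\begin{equation}\label{second}
\int_RW^2\le\|w_i\|_2^2\le Ct^{a_*+C\gamma}\sfb(R)^4+\text{negligible}.
\end{equation}
The constants multiplying $\gamma$ in the exponents depend only on $d$. Take the geometric mean of \eqref{first} and \eqref{second}, and choose $\gamma$ small.
\end{proof}

\subsection{Proof of the key estimate}

\begin{proof}[Proof of Proposition \ref{key}(a)]
We first choose integers $N_0<\dots<N_{n+1}$ and numbers $K_i,\delta_i$. Let $D_i:=C2^{\ell N_i}$ be the constant in \eqref{trivial} for $N=N_i$. As soon as $N_i$ is chosen, we fix $K_i\ge K_*$ such that
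\[
CD_i2^{N_i/2}/K_i\le\eps2^{-i},
\]
with $C$ as in Lemma \ref{irregular}.

Take $N_0\ge N_*$ with $C4^{-N_0}\le\eps2^{-N_0}$, where $C$ is as in Lemma \ref{flat}. Take $\delta_0$ so small that $\si(R)\le\delta_0\sm(R)$ implies
\begin{equation}\label{d0}
\sum_{\D_{N_0}(R)}\si^2\le\eps\,2^{-N_0}2^{-A_0N_0}\sm(R)^2 .
\end{equation}
Lemma \ref{narrow}, applied with $K_0$ and $\delta_0$, gives $S$, $n$ and $\eta$. Put $N_1:=N_0+S$ and $\delta_1:=\eta$.

For $i=1,\dots,n$ in turn, apply Lemma \ref{broad} with $K_i$, $\delta_i$, the class $\mathcal I_{n-i}$ and $A:=2A_0+2$. Choose $N_{i+1}\ge2N_i$ so large that $N:=N_{i+1}-N_i$ satisfies
\begin{equation}\label{Ni}
D_iC'\big(2^{(a_*-2\sigma)N}+2^{-AN+A_0N_{i+1}}\big)\le\eps\,2^{(a_*-\sigma)N_{i+1}}.
\end{equation}
Then choose $\delta_{i+1}\le\eta_N$ so small that, for every $K_i$-regular cube $R$,
\begin{equation}\label{inherit}
[q]_{R^{(N)}}\le\delta_{i+1}\sm(R^{(N)})\quad\Longrightarrow\quad[q]_R\le\delta_i\sm(R).
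\end{equation}

For $Q\in\F$ write $Q_i:=Q^{(N_i)}$. We assign $Q$ to the first of the following classes that applies, and we estimate the sum of $\si(Q)^2$ over each class.

\emph{Class 1: $\sX(Q_i)\le2^{-A_0N_i}\sm(Q_i)^2$ for some $i$.} By Lemma \ref{flat}, the contribution is at most $\sum_i\sum_{\F^{(N_i)}}(\eps2^{-N_i}\sX+C_{N_i}\se^2)$.

\emph{Class 2: $Q_i$ is not $K_i$-regular for some $i\le n$.} By \eqref{trivial} and Lemma \ref{irregular}, the contribution is at most $2\eps\sum_j2^{-j/2}\sum_{\F^{(j)}}\sX$.

\emph{Class 3: $\se(Q_{n+1})>\delta_{n+1}\sm(Q_{n+1})$.} By \eqref{trivial}, the contribution is at most $D_{n+1}\delta_{n+1}^{-2}\sum_{\F^{(N_{n+1})}}\se^2$.

For the remaining cubes we construct lists $I_i\in\mathcal I_{n+1-i}$ with $[I_i]_{Q_i}\le\delta_i\sm(Q_i)$, in such a way that $I_i$ depends only on $Q_i$. Start with $I_{n+1}:=\{p\}$, where $p$ attains $\se(Q_{n+1})$. Suppose that $I_{i+1}$ is defined and $i\geq1$. If $Q_i$ is $(I_{i+1},\delta_i)$-broad, we stop. Otherwise we choose a frame $F$ that violates broadness and put $I_i:=(I_{i+1})_F$. The required bound then follows from \eqref{inherit}.

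\emph{Class 4: the construction stops at some $i\ge1$.} Apply \eqref{trivial} in each $Q_i$ and Lemma \ref{broad} in each $Q_{i+1}$. Since $Q$ is not in Class 1, we have $\sm(Q_{i+1})^2\le2^{A_0N_{i+1}}\sX(Q_{i+1})$. By \eqref{Ni}, the contribution is at most $\eps\sum_i2^{(a_*-\sigma)N_{i+1}}\sum_{\F^{(N_{i+1})}}\sX$.

\emph{Class 5: the construction reaches $I_1$.} Lemma \ref{narrow} gives $\si(Q_0)\le\delta_0\sm(Q_0)$. Since $Q$ is not in Class 1, \eqref{d0} bounds the contribution by $\eps2^{-N_0}\sum_{\F^{(N_0)}}\sX$.

As $a_*-\sigma\ge-\frac12$, these bounds add up to the assertion with $5\eps$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(b)]
Let $S\ge N_*$ and $Q\in\D_S(R)$. Take a bump between $1_{B_Q}$ and $1_{2B_Q}$, and average its translates by $v\in V_R$ with $|v|\le l_R$. This gives
\[
\nu(B_Q)\le C2^{-\ell S}\nu(B_R)+C_Sl_R^{\ell/2}\si(R).
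\]
Multiply by $l_Q^{-\ell}\nu(B_Q)$ and sum. With $C_0$ independent of $S$, we obtain
\begin{equation}\label{step}
\sum_{\D_S(R)}\sm^2\le C_0\sm(R)^2+C_S\si(R)^2 .
\end{equation}

To prove \eqref{growth} for a given $R$, we may replace $\nu$ by $\nu\res B_R$. For $N,j\geq0$ let $E_N:=\sum_{\D_N(R)}\sm^2$ and $E_{-j}:=\sm(R^{(j)})^2=2^{-\ell j}E_0$. Recall that $\sX(Q)\le C\sm(Q^{(N_*)})^2$. By \eqref{step} and part (a), for $N\ge N_\eps$,
\[
E_{N+S}\le C_0E_N+C_S\,\eps\sum_{j\ge0}2^{(a_*-\sigma)j}E_{N-j-N_*}+C_{N,S,\eps}\,\se(R)^2 .
\]
Suppose that $a_*>0$, and take $a$ with $(a_*-\sigma)_+<a<a_*$. Choose $S$ with $C_0\le\frac122^{aS}$, and then $\eps$ with $C_S\eps\sum_j2^{(a_*-\sigma-a)j}\le\frac12$. Since $a\le\ell$, we have $E_{-j}\le2^{-aj}E_0$. Induction on $N$ now gives \eqref{growth} with exponent $a$, contrary to the definition of $a_*$.
\end{proof}

\subsection{Conclusion of the proof}

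Let $\mathcal Q_n$ be the family of cubes of side $2^{-n}$. Take a partition of unity $(\phi_Q)_{Q\in\mathcal Q_n}$, smooth at scale $2^{-n}$, with $0\le\phi_Q\in C_c^\infty(3B_Q)$ and $\phi_Q\ge c$ on $2B_Q$. Let $G(z):=\exp(-1/(1-|z|^2))$ for $|z|<1$, extended by zero, and put
\[
\theta(y,s):=s^{-\ell}\int G\Big(\frac{y'-y}s\Big)\dd\nu(y'),\qquad\theta_n:=\theta(\,\cdot\,,20L2^{-n}).
\]
We use two more lemmas, which are proved in the next subsection.

\begin{lemma}\label{mono}
Let $\F\subset\mathcal Q_n$ and $\omega:=\sum_{Q\in\F}\phi_Q$. Let $\Gamma$ be the union of the sets $3B_Q\cap3B_{Q'}$ with $Q\in\F$ and $Q'\in\mathcal Q_n\setminus\F$. Then, for $0<\eta<1$,
\[
\int\omega\,(\theta_{n+1}-\theta_n)\dd\nu\le\sum_{Q\in\F}\Big(\frac C\eta\,\si(Q)^2-c\,\sX(Q)+\eta\,l_Q^{-\ell}\nu(\Gamma\cap3B_Q)^2\Big).
\]
\end{lemma}

From now on $\nu:=|\mu|$, extended by zero, and $P$ is the polar of $\mu$. Fix the usual $3^d$ shifted dyadic grids, so that every ball lies in a cube of comparable size from one of them. We call a compact set $E\subset\Omega$ \emph{admissible} if, for some $r_0>0$, every such cube $S$ with $S\cap E\ne\emptyset$ and $l_S\le r_0$ satisfies $\nu(S)>0$ and $\nu(S)^{-1}\int_SP\dd\nu\in\mathcal K$.

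\begin{lemma}\label{polar}
Let $E$ be admissible. There are numbers $\eps_n\to0$ such that the following holds for all large $n$ and all $M\ge1$. Let $\F$ be a family of cubes of side at most $2^{-n}$. Suppose that for each $Q\in\F$ there is $x\in E$ with
\begin{equation}\label{alive}
|x-x_Q|\le9r_Q\qquad\text{and}\qquad\nu(B(x,s))\le Ms^\ell\quad\text{for all }s>2l_Q .
\end{equation}
Then $\sum_\F\se^2\le M\eps_n$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By the martingale convergence theorem and Egorov's theorem, $\nu$-almost all of $\Omega_\ell$ is covered by countably many admissible sets, each with its own $\mathcal K$. Compact subsets of admissible sets are admissible. Fix an admissible $E$.

\emph{Step 1: A stopping time.} For $M\ge1$ and $x\in E$ let
\[
s(x):=\sup\{s>0:\nu(B(x,s))>Ms^\ell\}\le(\nu(\R^d)/M)^{1/\ell},
\]
with $\sup\emptyset:=0$. Put $\kappa:=1/(6L)$ and define the $\kappa$-Lipschitz function
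\[
\rho(y):=\max\Big\{\kappa\dist(y,E),\ \sup_{x\in E}\big(s(x)-\kappa|x-y|\big)\Big\}.
\]
Let $\F_n:=\{Q\in\mathcal Q_n:\inf_{3B_Q}\rho\le2^{-n}\}$, and define $\omega_n$ and $\Gamma_n$ as in Lemma \ref{mono}. Then
\[
\omega_n=1\ \text{on }\{\rho\le2^{-n}\},\qquad\omega_n=0\ \text{on }\{\rho>2^{1-n}\},\qquad\Gamma_n\subset\{2^{-n}<\rho\le2^{1-n}\}.
\]
So $\omega_{n+1}\le\omega_n$, and the sets $\Gamma_n$ are disjoint. Also $\F_{n+1}^{(1)}\subset\F_n$.

If $Q\in\F_n$, take $y\in\overline{3B_Q}$ with $\rho(y)\le l_Q$ and a point $x\in E$ nearest to $y$. Then $\kappa|x-y|\le l_Q$ and $s(x)\le2l_Q$, so \eqref{alive} holds. In particular, $\nu(3B_Q)\le CMl_Q^\ell$.

Sum Lemma \ref{mono} over $n_1\le n\le N$, with $n_1$ large. The boundary terms add up to at most $C\eta M\nu(\R^d)$. Apply Proposition \ref{key}, with $a_*=0$ and $\eps$ a small multiple of $\eta$, to absorb the terms $\si^2$ into the terms $-c\,\sX$. This produces terms $\se^2$, which are controlled by Lemma \ref{polar}. It also produces terms from generations $n<n_1$, which are controlled by $\sum_{\mathcal Q_n}(\sX+\se^2)\le C2^{n\ell}\nu(\R^d)^2$. Summing by parts and letting $N\to\infty$, we obtain
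\begin{equation}\label{final}
\sum_{n\ge n_1}\int(\omega_n-\omega_{n+1})\theta_{n+1}\dd\nu+c\sum_{n\ge n_1}\sum_{\F_n}\sX\le C(n_1,\eta,\nu)+M\big(C\eta\,\nu(\R^d)+C_\eta\eps_{n_1}\big).
\end{equation}
None of the constants depends on $M$.

\emph{Step 2: Proof of (i).} Suppose that $\theta^{*\ell}=\infty$ on $E$, so that $s(x)>0$ on $E$. Call $x\in E$ \emph{dominant} if $\rho(x)\le2s(x)$. If $x$ is not dominant, there is $x'\in E$ with $s(x')>2s(x)+\kappa|x-x'|$. Since $s$ is bounded, iteration ends at a dominant point $x''$ with $\kappa|x-x''|\le s(x'')$. Hence the closed balls $\bar B(x,s(x)/\kappa)$ with dominant centres cover $E$. By the $5r$-covering lemma, there are dominant points $x_i$, with $s_i:=s(x_i)$, such that the balls $B_i:=\bar B(x_i,s_i)$ are disjoint and
\[
\nu(E)\le\sum_i\nu\big(\bar B(x_i,5s_i/\kappa)\big)\le CM\sum_is_i^\ell\le C\sum_i\nu(B_i).
\]

Let $y\in B_i$. Then $s_i/2\le\rho(y)\le3s_i$. For large $M$ this gives $\omega_{n_1}(y)=1$, while $\omega_n(y)=0$ for large $n$. If $\omega_n(y)\ne\omega_{n+1}(y)$, then $s_i/8\le2^{-n-1}\le3s_i$, and hence $\theta_{n+1}(y)\ge cs_i^{-\ell}\nu(B_i)\ge cM$. So the first term of \eqref{final} is at least $cM\nu(E)$. Divide by $M$ and let $M\to\infty$, then $n_1\to\infty$, then $\eta\to0$. We get $\nu(E)=0$.

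Thus $\theta^{*\ell}<\infty$ almost everywhere in $\Omega_\ell$. The second assertion of (i) follows because $\nu\res\{\theta^{*\ell}<\infty\}\ll\H^\ell$; see \cite[Theorem 6.9]{M}.

\emph{Step 3: Proof of (ii).} By (i), it suffices to consider an admissible $E$ on which $\theta^{*\ell}>0$ and, for some $M$, $s\equiv0$. Then $\rho=0$ on $E$, so $\F_n$ contains all cubes of $\mathcal Q_n$ that meet $E$. Let
\[
\beta(x,r)^2:=\inf_Ar^{-\ell-2}\int_{B(x,r)}\dist(y,A)^2\dd\nu,
\]
where $A$ ranges over affine $\ell$-planes. If $x\in Q$, $\nu(Q)>0$ and $l_Q/2\le r\le l_Q$, then $\beta(x,r)^2\le C\sfb(Q)^2/\nu(Q)$. Therefore, by \eqref{final},
\[
\int_E\int_0^{2^{-n_1}}\beta(x,r)^2\,\frac{\mathrm dr}r\dd\nu(x)\le C\sum_{n\ge n_1}\sum_{\F_n}\sfb^2<\infty .
\]
By a theorem of Azzam and Tolsa \cite[Theorem 1.1]{AT}, a finite measure is $\ell$-rectifiable if, almost everywhere, its upper $\ell$-density is positive and finite and $\int_0^1\beta^2\,\mathrm dr/r<\infty$. This applies to $\nu\res E$, which has the same upper density as $\nu$ almost everywhere on $E$.
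\end{proof}

\subsection{Auxiliary results}

\begin{proof}[Proof of Lemma \ref{mono}]
Let $r:=L2^{-n}$. Since
\[
\theta_{n+1}-\theta_n=\int_{10r}^{20r}(-s\partial_s\theta)\,\frac{\mathrm ds}s,
\]
it suffices to estimate $\int\omega\,(-s\partial_s\theta)\dd\nu$ for a fixed $s\in[10r,20r]$. Rescale so that $s=1$. We have $\nabla G=-zG_1$ with $G_1\ge G$, and $zG$ is the gradient of a smooth function supported in the closed unit ball. With $z:=y'-y$, put
\[
a(y):=\int zG(z)\dd\nu(y'),\qquad b_Q(y):=\int|\Pi_Q^\perp z|^2G_1(z)\dd\nu(y').
\]
On $3B_Q$, the field $\Pi_Qa$ and its derivatives up to order $7n_0$ are $O(\si(Q))$. Moreover, $\int\phi_Qb_Q\dd\nu\ge c\,\sfb(Q)^2$.

The identity $\ell G+z\cdot\nabla G=\Div(G\,\Pi_Qz)-|\Pi_Q^\perp z|^2G_1$ gives $-s\partial_s\theta=-\Div(\Pi_Qa)-b_Q$ for every $Q$. Hence
\[
\omega\,(-s\partial_s\theta)=-\sum_{Q\in\F}\big(\Div(\phi_Q\Pi_Qa)+\phi_Qb_Q\big)+\mathcal R,\qquad\mathcal R:=\sum_{Q\in\F}\nabla\phi_Q\cdot\Pi_Qa .
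\]
The divergence involves only derivatives along $V_Q$, so $|\int\Div(\phi_Q\Pi_Qa)\dd\nu|\le C\si(Q)^2$. Also $\int_\Gamma|\mathcal R|\dd\nu\le C\sum_{Q\in\F}\si(Q)\nu(\Gamma\cap3B_Q)$, to which we apply Young's inequality.

It remains to consider points $y\in\bigcup_{Q\in\F}3B_Q\setminus\Gamma$ with $\theta:=\theta(y,1)>0$. Let $Q$ be the cube that contains $y$. All cubes $Q'$ with $y\in3B_{Q'}$ belong to $\F$, so
\[
\mathcal R(y)=\sum_{Q'}\nabla\phi_{Q'}\cdot(\Pi_{Q'}-\Pi_Q)a .
\]
Fix such a $Q'$ and put $\iota:=\si(Q)+\si(Q')$ and $b:=b_Q(y)$. We claim that
\begin{equation}\label{tilt}
|(\Pi_{Q'}-\Pi_Q)a(y)|\le C\iota\,(b/\theta)^{1/2}+C\iota^2/\theta .
\end{equation}
If $b>\theta/2$, this is clear because the left side is at most $C\iota$. Otherwise, let $\tau:=\|\Pi_{Q'}-\Pi_Q\|$, which we may assume positive. There are unit vectors $v\in V_{Q'}$ and $e\in V_Q^\perp$ with $v-\Pi_Qv=\tau e$. Differentiating the test function $(z\cdot e)G(z)$ in this direction gives
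\[
\tau(\theta-b)\le\tau\int\big(G-(z\cdot e)^2G_1\big)\dd\nu\le C\iota .
\]
Thus $\tau\le C\iota/\theta$. Since $|a|\le C\iota+(\theta b)^{1/2}$ by Cauchy--Schwarz, \eqref{tilt} follows.

As $\phi_Q(y)\ge c$, Young's inequality now yields
\[
|\mathcal R(y)|\le\tfrac12\phi_Q(y)b_Q(y)+\frac C{\theta(y,1)}\sum_{Q'\in\F:\,y\in3B_{Q'}}\si(Q')^2 .
\]
Covering $3B_{Q'}$ by boundedly many balls of radius $\frac14$ shows that $\int_{3B_{Q'}}\theta(y,1)^{-1}\dd\nu\le C$. The lemma follows, since $-\sfb^2=\si^2-\sX$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{polar}]
For $Q\in\F$, choose a shifted cube $S\supset B_Q\cup\{x\}$ with $l_S\le Cl_Q$, where $x$ is as in \eqref{alive}. Then $\nu(S)\le CMl_Q^\ell$, and each $S$ arises from boundedly many $Q$. For large $n$ we have $B_Q\subset\Omega$, and the mean $\lambda$ of $P$ on $S$ lies in $\mathcal K$.

Let $r:=r_Q$ and $\varphi\in\mathcal T^{n_0}(B_Q)$, and put
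\[
\Phi:=\big(\AA^k(r\partial)\lambda\big)\,p_\lambda^{d+1}(r\partial)\varphi,\qquad f:=\AA^k(r\partial)^T\Phi .
\]
Then $f$ is $C/r$-Lipschitz and $\lambda\cdot f=\bar p_\lambda(r\partial)\varphi$. Testing $\A\mu=0$ with $r^k\Phi$ gives $|\int f\cdot P\dd\nu|\le Cr\,\nu(S)$.

On $S$ we have $P-\lambda=\sum_{S'\subset S}\Delta_{S'}$, where the $\Delta_{S'}$ are the martingale differences of $P$ with respect to $\nu$ in the grid of $S$. They have mean zero, so
\[
\Big|\int f\cdot(P-\lambda)\dd\nu\Big|\le C\sum_{S'\subset S}\frac{l_{S'}}{l_S}\,\nu(S')^{1/2}\|\Delta_{S'}\|_{L^2(\nu)}.
\]
By Cauchy--Schwarz,
\[
\se(Q)^2\le CM\Big(\sum_{S'\subset S}\frac{l_{S'}}{l_S}\|\Delta_{S'}\|_{L^2(\nu)}^2+l_S^2\,\nu(S)\Big).
\]
Summing over $Q$ proves the lemma with
\[
\eps_n:=C\sum_{l_{S'}\le C2^{-n}}\|\Delta_{S'}\|^2_{L^2(\nu)}+C4^{-n}\nu(\R^d),
\]
where the sum runs over all the grids. By orthogonality of martingale differences, $\eps_n\to0$.
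\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{conj}]
The polar is a unit vector, so $\Omega_\ell$ has full $|\mu|$-measure and Theorem \ref{main} applies. The last assertion follows by comparison with the flat measures of Remark \ref{sharp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{odd}]
A real form of odd degree has a nontrivial zero in every $2$-plane, so $\Lambda^2_\A=\R$. Vanishing identically on a given $2$-plane imposes $k+1$ independent linear conditions, and $k+1>2(d-2)=\dim\Gr(2,d)$. Hence a generic form vanishes identically on no $2$-plane. This means that $\NN^{d-2}_\A=\{0\}$, and Corollary \ref{conj} applies with $\ell=d-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pot}]
Following \cite{VS}, let $\A$ be the homogeneous operator with symbol
\[
\det(\BB^T\BB)\,\mathrm{Id}-\BB\operatorname{adj}(\BB^T\BB)\,\BB^T .
\]
Then $\A\mathscr B=0$, and the kernel of this symbol at $\xi\ne0$ is $\operatorname{im}\BB(\xi)$. The hypothesis therefore says that $\NN^{\ell-1}_\A=\{0\}$. Apply Corollary \ref{conj} to $\mu=\mathscr Bu$.
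\end{proof}

\begin{thebibliography}{99}
\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{AR20} A. Arroyo-Rabasa, \emph{An elementary approach to the dimension of measures satisfying a first-order linear PDE constraint}, Proc. Amer. Math. Soc. 148 (2020).
\bibitem{AR26} A. Arroyo-Rabasa, \emph{Complex-ellipticity, dimensional estimates and plane wave rigidity in $BV^{\mathbb A}$}, arXiv:2606.12061.
\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.
\bibitem{Ay} R. Ayoush, \emph{On finite configurations in the spectra of singular measures}, arXiv:2108.12036.
\bibitem{ASW} R. Ayoush, D. Stolyarov and M. Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. 37 (2021).
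\bibitem{AW} R. Ayoush and M. Wojciechowski, \emph{On dimension and regularity of bundle measures}, arXiv:1708.01458.
\bibitem{AT} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015).
\bibitem{Be} I. Bejenaru, \emph{The multilinear restriction estimate: a short proof and a refinement}, Math. Res. Lett. 24 (2017); arXiv:1601.03336.
\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque 193 (1991).
\bibitem{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathscr A$-free measures and applications}, Ann. of Math. 184 (2016), 1017--1039.
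\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1990.
\bibitem{M} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem{S} D. Stolyarov, \emph{Dimension estimates for vectorial measures with restricted spectrum}, arXiv:2010.14961.
\bibitem{VS} J. Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. 15 (2013).
\end{thebibliography}

\end{document}
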